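\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}

\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\sech}{sech}

\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section} \numberwithin{thm}{section}

\begin{document}
\title[Critical results for the boson star equation]{Critical well-posedness and asymptotic completeness for the radial boson star equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
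Global well-posedness of the boson star equation is proved in the critical space of radial square-integrable functions on $\R^3$, for all data below the Chandrasekhar mass, and for all data if the interaction is repulsive. Uniqueness is unconditional. In the massless case every such solution approaches a free wave times a logarithmic phase, the map to the scattering data is a homeomorphism, and the flow is not uniformly continuous on any neighborhood of the origin. The main tools are a frequency dependent gauge transform and an interaction Morawetz estimate at the level of $L^2$.
\end{abstract}
\subjclass[2020]{Primary: 35Q55; Secondary: 35Q40, 35P25}
\maketitle

\section{Introduction}
Let $m\geq 0$ and $\sigma\in\{-1,1\}$. This paper is concerned with the Cauchy problem for the boson star equation
\begin{equation}\label{eqn}
\begin{split}
-i\partial_t u+\sqrt{m^2-\Delta}\,u&=\sigma(|\cdot|^{-1}*|u|^2)u,\\
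u(0,\cdot)&=\varphi,
\end{split}
\end{equation}
where $u:I\times\R^3\to\C$. The attractive case $\sigma=1$ is the mean field model for gravitating relativistic bosons \cite{ES}. For $m=0$, \eqref{eqn} is the endpoint $\alpha=1$ of the family of fractional Hartree equations with dispersion $(-\Delta)^{\alpha/2}$ and kernel $|\cdot|^{-\alpha}$, and it is invariant under
\begin{equation}\label{scale}
u(t,x)\mapsto\lambda^{\frac32}u(\lambda t,\lambda x),\qquad\lambda>0.
\end{equation}

Regular solutions conserve the mass $M(u)=\|u\|_{L^2}^2$ and the energy
\[
E(u)=\frac12\la\sqrt{m^2-\Delta}\,u,u\ra-\frac\sigma4\la(|\cdot|^{-1}*|u|^2)u,u\ra .
\]
Since \eqref{scale} preserves the mass, the critical space is $L^2(\R^3)$. The Chandrasekhar mass $M_c$ is the largest constant for which
\begin{equation}\label{GN}
\frac12\iint\frac{|u(x)|^2|u(x')|^2}{|x-x'|}\,dx\,dx'\leq\frac{M(u)}{M_c}\|(-\Delta)^{\frac14}u\|_{L^2}^2
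\end{equation}
holds on $H^{1/2}(\R^3)$. It is the mass of the radial ground state $Q$, which solves $\sqrt{-\Delta}\,Q+Q=(|\cdot|^{-1}*Q^2)Q$, see \cite{LY,L} and, for uniqueness, \cite{CGWY}.

Lenzmann \cite{L} proved that \eqref{eqn} is locally well-posed in $H^{1/2}$, that a solution continues as long as its $H^{1/2}$-norm stays bounded, and that it is global if $\sigma M(\varphi)<M_c$. Fr\"ohlich and Lenzmann \cite{FL} showed that radial data in $C_c^\infty$ of negative energy blow up in finite time. Herr and Lenzmann \cite{HL} obtained local well-posedness in $H^s$ for $s>\frac14$, and for $s>0$ in the radial case. They left open whether there is a flow on radial $L^2$-data. Using solitary waves, they proved that it cannot be locally uniformly continuous if it exists.

For $1<\alpha\leq2$, Herr and Yang \cite{HY} reached the critical space: radial $L^2$-data give local solutions, and small ones scatter. Their bilinear estimate gains a factor $(\mu/\lambda)^{(\alpha-1)/2}$ when two waves of frequency $\lambda$ produce a density of frequency $\mu\ll\lambda$. This gain disappears at $\alpha=1$. For $\alpha=2$, large data scattering in $L^2$ is due to Miao, Xu and Zhao \cite{MXZ} in the radial case and to Ma, Miao, Rosenzweig and Zheng \cite{MMRZ} in general.

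At $\alpha=1$ the interaction is of long range, and linear scattering fails \cite{CO}. Pusateri \cite{P} proved modified scattering for $m>0$ and small, smooth and localized data. For the short range Yukawa kernel there are small data scattering results at low regularity, see \cite{HT} and, for a related Dirac equation at the critical regularity, \cite{CHL}. For the Coulomb kernel we know of no earlier well-posedness result in the critical space, even for small data and short times, and of no scattering result for large data, even smooth ones.

Our aim is to develop the critical theory of \eqref{eqn} for large data in the space $L^2_{rad}(\R^3)$ of radial functions. For such functions Newton's theorem gives $|\cdot|^{-1}*|u|^2\leq M(u)/|x|$, so the nonlinearity belongs to $H^{-1}$ by Hardy's inequality. A \emph{solution} is any $u\in C(I,L^2_{rad}(\R^3))$ which satisfies \eqref{eqn} in the sense of distributions. Uniqueness always refers to this class. Let
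\[
\cB:=\{\varphi\in L^2_{rad}(\R^3):\sigma M(\varphi)<M_c\},
\]
which is the whole space if $\sigma=-1$. The first main result is global well-posedness.

\begin{thm}\label{thm:global}
Let $m\geq0$. For every $\varphi\in\cB$ there is a unique solution $u\in C(\R,L^2_{rad}(\R^3))$ of \eqref{eqn}. Its mass is conserved, and $\varphi\mapsto u$ is continuous from $\cB$ to $C([-T,T],L^2_{rad}(\R^3))$ for every $T>0$.
\end{thm}

The second main result classifies these solutions by their asymptotics when $m=0$. Define $S(t)=e^{-it\sqrt{-\Delta}}$ and the scalar phase
\[
\Theta_u(t):=\sigma\int_0^t\int_{\R^3}\frac{|u(s,x)|^2}{\max\{|x|,1+|s|\}}\,dx\,ds .
\]

\begin{thm}\label{thm:scat}
Let $m=0$. For every $\varphi\in\cB$ there are $\varphi_\pm\in\cB$ such that
\[
\|u(t)-e^{i\Theta_u(t)}S(t)\varphi_\pm\|_{L^2}\to0,\qquad\frac{\Theta_u(t)}{\log|t|}\to\pm\sigma M(\varphi)\qquad(t\to\pm\infty).
\]
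The maps $\varphi\mapsto\varphi_\pm$ preserve the mass and are homeomorphisms of $\cB$ onto $\cB$.
\end{thm}

Local well-posedness holds for any mass.

\begin{thm}\label{thm:local}
Let $m\geq0$. For every $\varphi\in L^2_{rad}(\R^3)$ there is a unique maximal solution $u$, and its mass is conserved. There are absolute constants $\eps,c>0$ such that $u$ exists for $|t|\leq cR/(1+M(\varphi))$ whenever $\int_{|x|\leq2R}|\varphi|^2\leq\eps$. If $u$ exists on a compact interval $I\ni0$ and $\varphi_k\to\varphi$ in $L^2_{rad}$, then the corresponding solutions exist on $I$ for large $k$ and converge to $u$ in $C(I,L^2)$. If $\varphi\in H^{1/2}$, then $u\in C(I,H^{1/2})$.
\end{thm}

In contrast to the case $\alpha>1$, the flow is not smooth even for small data.

\begin{thm}\label{thm:unif}
Let $m=0$ and $T>0$. The map $\varphi\mapsto u(T)$ is not uniformly continuous on any neighborhood of the origin in $\cB$.
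\end{thm}

The threshold $M_c$ is sharp. For $\sigma=1$ and $m=0$ the solution $e^{it}Q$ has mass $M_c$ and does not disperse. For $\sigma=1$ and $m\geq0$ the blowup solutions of \cite{FL} exist at every larger mass, and by the last assertion of Theorem \ref{thm:local} they cannot be continued in $L^2$. For $\sigma=1$ and $m>0$ there are standing waves of every mass below $M_c$ \cite{LY}, so the conclusion of Theorem \ref{thm:scat} is false there. We make no claim about the asymptotics for $m>0$, or about non-radial data.

The proofs rest on two ideas. First, a radial wave of frequency $\lambda$ which crosses the origin acquires a phase of order $\log\lambda$. This phase is unbounded, but it varies by $O(1)$ between neighboring cells of phase space. We compare two solutions after removing their relative phase, and we show that the potential is sensitive only to these local variations. Frequency dependent gauges and frequency envelopes go back to Tao \cite{T}. Norms along characteristics similar to ours were used for a one-dimensional Dirac equation by Candy \cite{C}.

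Second, as no energy is available, we truncate the virial identity by using a bounded function of the generator of dilations. Such observables were used for Schr\"odinger equations by Soffer \cite{S} and by Liu and Soffer \cite{LS}. The truncation separates a core from incoming and outgoing shells. The attraction of the core by the shells is not an error term. We compensate for it by a two-particle functional, in the spirit of the interaction Morawetz estimates of \cite{CKSTT,D}. The weight in this functional comes from the Airy operator. It works for masses up to $2.7$, which is just enough because $M_c\leq6\pi/7<2.7$.

\subsection{Notation}\label{subsec:not}
We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and the inner product of $L^2(\R)$, the latter being linear in the first entry. Further, $\la x\ra=(1+x^2)^{1/2}$, $\widehat f$ is the unitary Fourier transform, and $\gamma:=\frac1{100}$.

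The map $u\mapsto w(x)=\sqrt{2\pi}\,x\,u(|x|)$ is unitary from $L^2_{rad}(\R^3)$ onto the space $\cH$ of odd functions in $L^2(\R)$. It transforms $-\Delta$ into $D^2$, where $D=-i\partial_x$. We write $\sqrt{m^2+D^2}=|D|+B$, so that $0\leq B\leq m$. For a bounded measurable real function $n(t,r)$ we consider the linear equation
\begin{equation}\label{lin}
i\partial_tv=(|D|+B-V)v,\qquad V(t,x)=\int_{|x|}^\infty\frac{n(t,r)}{r^2}\,dr,
\end{equation}
for $v\in C(I,\cH)$. By Hardy's inequality $V$ maps $\cH\cap H^1$ to $\cH$, and by duality it maps $\cH$ to odd distributions in $H^{-1}$. By Newton's theorem, $u$ solves \eqref{eqn} if and only if $w$ solves \eqref{lin} with
\[
n=n_w(t,r):=\sigma\int_{-r}^r|w(t,x)|^2dx .
\]
We then call $w$ a \emph{nonlinear solution} and denote its potential by $V_w$. The phase becomes $\Theta_w(t)=\int_0^tV_w(s,1+|s|)\,ds$. The symmetry $w(t)\mapsto\overline{w(-t)}$ reverses time.

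The letters $\lambda,\mu,\nu$ denote numbers in $2^\Z$, and $d_{\lambda\mu}:=\min\{\lambda/\mu,\mu/\lambda\}$. Fix a real $\chi\in C_c^\infty((\frac12,2))$ with $\sum_\lambda\chi(\xi/\lambda)^2=1$ for $\xi>0$, and set
\[
P_\lambda=\chi(D/\lambda),\qquad E_\lambda f(x)=(P_\lambda f)(x)-(P_\lambda f)(-x).
\]
Note that $P_\lambda$ selects positive frequencies only. For $v\in\cH$ we put $v_\lambda=P_\lambda v$. Then
\[
v=\sum_\lambda E_\lambda v_\lambda,\qquad\|v\|^2=2\sum_\lambda\|v_\lambda\|^2,\qquad\la E_\lambda f,v\ra=2\la f,v_\lambda\ra ,
\]
and hence $\|\sum_\lambda E_\lambda f_\lambda\|^2\leq2\sum_\lambda\|f_\lambda\|^2$ for any sequence $(f_\lambda)$ in $L^2(\R)$. The operators $P_\lambda$, $E_\lambda$ and $\lambda^{-1}\partial_xP_\lambda$ are bounded, uniformly in $\lambda$, in the norms
\[
\|f\|_{\lambda,s}:=\|\la\lambda x\ra^sf\|.
\]
Finally, for $v\in C(I,\cH)$ let $v_\lambda^*(z)=\sup_{t\in I}|v_\lambda(t,z+t)|$ and
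\[
\|v\|_{X(I)}^2=\sum_\lambda\|v_\lambda^*\|^2,\qquad\|v(t)\|_Y^2=\sum_\lambda\lambda\|v_\lambda(t)\|_{\lambda,-3/5}^2 .
\]

\section{Transport estimates for radial functions}\label{sec:lin}

\subsection{Commutators}
In this subsection the time is fixed. For $V$ as in \eqref{lin} and $\lambda\in2^\Z\cup\{0\}$ define
\[
[V]_\lambda:=\sup_{0<r<r'\leq2r}\la\lambda r\ra^{-\gamma}\,\frac{r^{2-\gamma}|V(r)-V(r')|}{(r'-r)^{1-\gamma}} .
\]
This quantity is nonincreasing in $\lambda$, and
\begin{equation}\label{Vn}
[V]_\lambda\leq2\sup_{r>0}\la\lambda r\ra^{-\gamma}|n(r)| .
\end{equation}
For $\lambda>0$ let
\[
V^\lambda(x):=V(\max\{|x|,\lambda^{-1}\}),\qquad\cC_\lambda[V]:=P_\lambda V-V^\lambda P_\lambda .
\]

\begin{lem}\label{lem:comm}
For all $\lambda,\mu$ and $f\in L^2(\R)$,
\[
\lambda^{-\frac12}\|\cC_\lambda[V]E_\mu f\|_{\lambda,7/10}\ls[V]_\lambda\,d_{\lambda\mu}^{3/4}\,\mu^{\frac12}\|f\|_{\mu,-7/10}.
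\]
\end{lem}
\begin{proof}
Put $s=\frac7{10}$, and suppose first that $\mu\leq4\lambda$. By scaling and homogeneity we may assume $\lambda=1$ and $[V]_1=\|f\|_{\mu,-s}=1$. Dyadic summation gives $|V(x)-V^1(x)|\ls|x|^{-1}\mathbf 1_{|x|\leq1}$. For $|x-x'|\leq1$ we have $|V^1(x)-V^1(x')|\ls\la x'\ra^{-2+2\gamma}$. Joining $x$ to $x'$ by unit steps, we find
\[
|V(x')-V^1(x)|\ls\la x-x'\ra^3|x'|^{-1}\la x'\ra^{-1+2\gamma}
\]
for all $x,x'$. Let $g=E_\mu f$. Since $P_1$ has a Schwartz kernel,
\begin{equation}\label{comm1}
\|\cC_1[V]g\|_{1,s}\ls\big\|\la x\ra^{s-1+2\gamma}|x|^{-1}g\big\| .
\end{equation}
On $|x|\leq\mu^{-1}$ we have $|g'|\ls\mu^{3/2}$, hence $|g(x)|\ls\mu^{3/2}|x|$ because $g$ is odd. As $s-1+2\gamma>-\frac12$, this region contributes $O(\mu^{2-s-2\gamma})$ to \eqref{comm1}. On $|x|\geq\mu^{-1}$ the weight in \eqref{comm1} is $O(\mu^{2-s-2\gamma}\la\mu x\ra^{-s})$, and $\|g\|_{\mu,-s}\ls1$. The claim follows since $2-s-2\gamma>\frac12+\frac34$.

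If $\mu\geq8\lambda$, then $P_\lambda E_\mu=P_\mu E_\lambda=0$. Since $V$ is even, the adjoint of $\cC_\lambda[V]E_\mu=P_\lambda VE_\mu$ is $P_\mu VE_\lambda=\cC_\mu[V]E_\lambda$. The claim follows from the first case by duality, because $[V]_\mu\leq[V]_\lambda$.
\end{proof}

By Schur's test, Lemma \ref{lem:comm} implies for $v\in\cH$ that
\begin{equation}\label{commY}
\sum_\lambda\lambda^{-1}\|\cC_\lambda[V]v\|_{\lambda,7/10}^2\ls[V]_0^2\,\|v\|_Y^2 .
\end{equation}

\subsection{The linear flow}
Let $v\in C(I,\cH)$ solve \eqref{lin}, and let $t_0\in I$. Then
\begin{equation}\label{transport}
(\partial_t+\partial_x-iV^\lambda)v_\lambda=i\,\cC_\lambda[V]v-iBv_\lambda .
\end{equation}
With $\tau_\lambda=\min\{1,\lambda|I|\}^{1/2}$ we have $\int_I\lambda\la\lambda(z+t)\ra^{-6/5}dt\ls\tau_\lambda^2$ for every $z$. Therefore
\begin{equation}\label{YX}
y_\lambda:=\lambda^{\frac12}\|\la\lambda x\ra^{-\frac35}v_\lambda\|_{L^2(I\times\R)}\ls\tau_\lambda\|v_\lambda^*\| .
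\end{equation}
We integrate \eqref{transport} along the lines $x=z+t$. The real potential $V^\lambda$ does not affect $|v_\lambda|$. The Cauchy-Schwarz inequality in $t$ and Lemma \ref{lem:comm} give
\begin{equation}\label{XY}
\|v_\lambda^*\|\leq\|v_\lambda(t_0)\|+m\|v_\lambda\|_{L^1(I,L^2)}+C\tau_\lambda\sup_{t\in I}[V(t)]_\lambda\sum_\mu d_{\lambda\mu}^{3/4}y_\mu .
\end{equation}
In particular, with the convention $m|I|=0$ for $m=0$,
\begin{equation}\label{XYsum}
\|v\|_{L^2(I,Y)}\ls\|v\|_{X(I)}\ls(1+m|I|)\|v\|_{L^\infty(I,L^2)}+\|n\|_{L^\infty}\|v\|_{L^2(I,Y)} .
\end{equation}

Let $\eps_0>0$ be a small absolute constant, fixed in the next proof. For a compact interval $I$ let $\cN(I,L,R)$ be the set of all $n$ such that $|n|\leq L$ on $I\times(0,\infty)$ and $|n|\leq\eps_0$ on $I\times(0,R]$. Fix an even $\zeta\in C_c^\infty((-2,2))$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $[-1,1]$.

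\begin{pro}\label{pro:lin}
Let $n\in\cN(I,L,R)$, $t_0\in I$ and $h\in\cH$. There is a unique solution $v\in C(I,\cH)$ of \eqref{lin} with $v(t_0)=h$. It satisfies $\|v(t)\|=\|h\|$ and
\begin{gather}
\|v_\lambda^*\|\leq C(m,|I|,L,R)\sum_\mu d_{\lambda\mu}^{2/3}\|h_\mu\|,\label{env}\\
\Big|\int\zeta(x/r)\big(|v(t,x)|^2-|h(x)|^2\big)dx\Big|\leq C\,\frac{|t-t_0|}{r}\|h\|^2\qquad(r>0),\label{locmass}
\end{gather}
where the constant in \eqref{locmass} is absolute. If $n$ ranges over $\cN(I,L,R)$ and $h$ over a compact set, then the solutions form a precompact subset of $C(I,\cH)$. If $n_k\in\cN(I,L,R)$, $n_k\to n$ pointwise and $h_k\to h$, then the solutions converge in $C(I,\cH)$.
\end{pro}
\begin{proof}
Let $v\in C(I,\cH)$ be any solution and $a_\lambda=\|v_\lambda^*\|$. The trivial bound $y_\mu\ls(\mu|I|)^{1/2}\|v\|_{L^\infty L^2}$ and \eqref{XY} show that $a_\lambda=O(1+\lambda^{1/2})$. Hence $\widetilde a_\nu:=\sum_\lambda d_{\nu\lambda}^{2/3}a_\lambda$ is finite. By \eqref{Vn},
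\[
\tau_\lambda[V(t)]_\lambda\leq2\eps_0+2L(|I|/R)^\gamma .
\]
If $|I|$ is small in terms of $m,L,R$, then \eqref{YX} and \eqref{XY} yield
\[
a_\lambda\leq2\|h_\lambda\|+C\eps_0\sum_\mu d_{\lambda\mu}^{3/4}a_\mu .
\]
We have $\sum_\lambda d_{\nu\lambda}^{2/3}d_{\lambda\mu}^{3/4}\ls d_{\nu\mu}^{2/3}$. For $\eps_0$ small enough it follows that $\widetilde a_\nu\leq4\sum_\lambda d_{\nu\lambda}^{2/3}\|h_\lambda\|$. This inequality can be iterated over consecutive short intervals. It proves \eqref{env}, and with it uniqueness.

If $V$ is bounded, then a solution exists by Duhamel iteration and its norm is constant. It satisfies \eqref{locmass}, since the symbol of $|D|+B$ is $1$-Lipschitz and hence the commutator of $|D|+B$ with $\zeta(\cdot/r)$ has norm $\ls r^{-1}\|\widehat{\zeta'}\|_{L^1}$.

Now consider any family of solutions with $n\in\cN(I,L,R)$ and $h$ in a compact set which have constant norm and satisfy \eqref{locmass}. It is uniformly tight in frequency by \eqref{env}, uniformly tight in space by \eqref{locmass}, and uniformly Lipschitz from $I$ to $H^{-1}$. By the Arzel\`a-Ascoli theorem it is precompact in $C(I,\cH)$. Moreover, if $n_k\to n$ pointwise, then $V_kg\to Vg$ in $L^2$ for $g\in\cH\cap H^1$ by dominated convergence. Thus limits of solutions are solutions.

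Applied to $n_k=n\mathbf 1_{r\geq1/k}$, this proves existence, conservation of the norm and \eqref{locmass} for every $n\in\cN(I,L,R)$. The same argument and uniqueness then give the last two assertions.
\end{proof}

Since $\frac23>\frac12$, \eqref{env} shows that $\|v\|_{X(I)}\ls\|h\|$, and that $v\in C(I,H^{1/2})$ if $h\in H^{1/2}$. If $w$ ranges over a compact subset of $C(I,\cH)$, then all $n_w$ belong to one class $\cN(I,L,R)$. In particular, Proposition \ref{pro:lin} applies to every nonlinear solution on every compact interval.

\subsection{Differences of solutions}
The next result gives uniqueness both for the initial value problem and for the problem with data at infinity.

\begin{pro}\label{pro:uniq}
Two nonlinear solutions $w,\widetilde w\in C(I,\cH)$ coincide in each of the following cases.
\begin{enumerate}[(a)]
\item $I=[0,T_0]$ and $w(0)=\widetilde w(0)$.
\item $m=0$, $I=[0,\infty)$, $\|e^{-i\Theta_w(t)}w(t)-e^{-i\Theta_{\widetilde w}(t)}\widetilde w(t)\|\to0$ as $t\to\infty$, and
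\begin{equation}\label{hyp}
\|w\|_{X(I)}<\infty,\qquad\|v\|_{L^2(I,Y)}\ls\|v(0)\|
\end{equation}
for all solutions $v$ of \eqref{lin} with potential $V_{\widetilde w}$.
\end{enumerate}
\end{pro}
\begin{proof}
By Proposition \ref{pro:lin}, \eqref{hyp} also holds in case (a). We work on $J=[0,T]$ with $T\to0$ in case (a), and on $J=[T,\infty)$ with $T\to\infty$ in case (b). The symbol $o(1)$ refers to these limits. Constants may depend on $w,\widetilde w,m$, but not on $T$. Let
\[
\widetilde V=V_{\widetilde w},\qquad W=V_{\widetilde w}-V_w,\qquad\delta=\sup_{t\in J}[W(t)]_0<\infty .
\]
We will show that $\delta\leq\delta/2$.

\emph{1. Step: The gauge.} In case (a) let $\vartheta=0$ and
\[
\theta_\lambda(t,x)=\int_0^tW^\lambda(s,x-t+s)\,ds .
\]
In case (b) let $\vartheta=\Theta_{\widetilde w}-\Theta_w$ and
\[
\theta_\lambda(t,x)=\vartheta(t)-\int_t^\infty\big(W^\lambda(s,x-t+s)-W(s,1+s)\big)ds .
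\]
In both cases $(\partial_t+\partial_x)\theta_\lambda=W^\lambda$. On $J$ we have, for $|x-x'|\leq\lambda^{-1}$,
\[
|W^\lambda(x)-W^{2\lambda}(x)|+|W^\lambda(x)-W^\lambda(x')|\ls\delta\lambda\la\lambda x\ra^{-2+\gamma}.
\]
After integration, $|\theta_\lambda(x)-\theta_{2\lambda}(x)|+|\theta_\lambda(x)-\theta_\lambda(x')|\ls\delta$ for such $x,x'$. We connect two arbitrary pairs $(\lambda,x)$ and $(\mu,x')$ through a frequency of size $\min\{\lambda,\mu,|x-x'|^{-1}\}$. This gives, for $t\in J$,
\begin{equation}\label{osc}
|\theta_\lambda(t,x)-\theta_\mu(t,x')|\ls\delta\big(1+\log d_{\lambda\mu}^{-1}+\log\la\min\{\lambda,\mu\}(x-x')\ra\big).
\end{equation}
Let $Z_\Lambda=\{(\lambda,z):\Lambda^{-1}\leq\lambda\leq\Lambda,\ |z|\leq\Lambda\}$. For fixed $\Lambda\geq1$,
\begin{equation}\label{small}
\sup_{t\in J,\ (\lambda,z)\in Z_\Lambda}|\theta_\lambda(t,z+t)-\vartheta(t)|\leq o(1)\,\delta .
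\end{equation}
Indeed, in case (a) the left side is $O(\delta\Lambda T)$, because $|W^\lambda|\ls\delta\lambda$. In case (b) it is $O(\delta\int_T^\infty\Lambda^{1-\gamma}s^{-2+\gamma}ds)$ for $T\gg\Lambda$.

For a sequence $f=(f_\lambda)\in\ell^2L^2$ we write
\[
f^\theta=\sum_\lambda E_\lambda(e^{i\theta_\lambda}f_\lambda),\qquad f^0=\sum_\lambda E_\lambda f_\lambda ,
\]
and we identify $w$ with $(w_\lambda)$, so that $w^0=w$.

\emph{2. Step: We claim that}
\begin{equation}\label{step2}
\sup_{t\in J}\|\widetilde w(t)-w^\theta(t)\|\leq o(1)\,\delta .
\end{equation}
Let $v$ solve \eqref{lin} with potential $\widetilde V$ and $\|v(t)\|=1$. Then $\la\widetilde w,v\ra$ is constant, and $\la w^\theta,v\ra=2\sum_\lambda\la e^{i\theta_\lambda}w_\lambda,v_\lambda\ra$. By \eqref{transport},
\begin{equation}\label{pair}
-i\frac{d}{dt}\la e^{i\theta_\lambda}w_\lambda,v_\lambda\ra=\sum_\mu\Gamma_{\lambda\mu}(e^{i\theta_\lambda})-\la e^{i\theta_\lambda}\cC_\lambda[W]w,v_\lambda\ra+\la[B,e^{i\theta_\lambda}]w_\lambda,v_\lambda\ra,
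\end{equation}
where
\[
\Gamma_{\lambda\mu}(g):=\la g\,\cC_\lambda[\widetilde V]E_\mu w_\mu,v_\lambda\ra-\la g\,P_\lambda E_\mu w_\mu,\cC_\lambda[\widetilde V]v\ra .
\]
By \eqref{commY}, the second term in \eqref{pair} sums absolutely to $O(\delta\|w\|_Y\|v\|_Y)$. In the third term $B$ acts on $w_\lambda$ or on $v_\lambda$, so its symbol may be cut off smoothly to $\xi\sim\lambda$. Its kernel is then $O(m\lambda\la\lambda x\ra^{-2})$, and by \eqref{osc} the term is $O(m\delta\|w_\lambda\|\|v_\lambda\|)$.

We turn to the first term. If $|g(x)|\leq\la\lambda x\ra^{1/10}$, then Lemma \ref{lem:comm} gives
\begin{gather*}
|\Gamma_{\lambda\mu}(g)|\ls d_{\lambda\mu}^{3/4}\,c_\lambda\,\mu^{\frac12}\|w_\mu\|_{\mu,-3/5},\\
c_\lambda:=\lambda^{\frac12}\|v_\lambda\|_{\lambda,-3/5}+\lambda^{-\frac12}\|\cC_\lambda[\widetilde V]v\|_{\lambda,7/10},
\end{gather*}
and $\|c\|_{\ell^2}\ls\|v\|_Y$. In particular all sums converge absolutely for almost every $t$. With $h=E_\mu w_\mu\in\cH\cap H^1$ we have the cancellation
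\[
2\sum_\lambda\Gamma_{\lambda\mu}(1)=\la\widetilde Vh,v\ra-\la h,\widetilde Vv\ra=0 .
\]
Thus, in the sum over $\lambda$ and $\mu$, we may replace $e^{i\theta_\lambda}$ by $e^{i\theta_\lambda(t,x)}-e^{i\theta_\mu(t,0)}$. By \eqref{osc} this function is $O(\delta d_{\lambda\mu}^{-1/4}\la\lambda x\ra^{1/10})$. By Schur's test the sum is $O(\delta\|w\|_Y\|v\|_Y)$.

In view of \eqref{hyp}, the oscillation of $\la\widetilde w-w^\theta,v\ra$ on $J$ is at most
\[
C\delta\big(\|w\|_{L^2(J,Y)}+m|J|\big)=o(1)\,\delta .
\]
In case (a), $\widetilde w-w^\theta$ vanishes at $t=0$. In case (b) it tends to zero as $t\to\infty$, because $\|w^\theta-e^{i\vartheta}w\|\to0$ by \eqref{small} and dominated convergence with majorant $(w_\lambda^*)$. Since $v(t)$ can be any unit vector in $\cH$, \eqref{step2} follows.

\emph{3. Step: The effect of the gauge on the density.} Fix $t\in J$ and $0<r<r'\leq2r$, and let
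\[
\Delta_s(f,g)=\int_{-s}^s\big(f^\theta\overline{g^\theta}-f^0\overline{g^0}\big)dx .
\]
We claim that
\begin{equation}\label{step3}
\frac1{r'-r}\int_r^{r'}|\Delta_s(f,g)|\,ds\ls\delta\Big(\frac r{r'-r}\Big)^\gamma\|f\|_{\ell^2L^2}\|g\|_{\ell^2L^2}.
\end{equation}
If $\kappa_\lambda$ denotes the convolution kernel of $P_\lambda$, then
\begin{gather*}
|\Delta_s(f,g)|\leq2\sum_{\lambda,\mu,\pm}\iint|k^\pm_{\lambda\mu}(x,x')|\,|\theta_\lambda(x)-\theta_\mu(x')|\,|f_\lambda(x)g_\mu(x')|\,dx\,dx',\\
k^\pm_{\lambda\mu}(x,x')=\int_{-s}^s\kappa_\lambda(y-x)\overline{\kappa_\mu(\pm y-x')}\,dy .
\end{gather*}
For the sign $+$ and $d_{\lambda\mu}\geq\frac14$ we have $|k^+_{\lambda\mu}|\ls\lambda\la\lambda(x-x')\ra^{-2}$. By \eqref{osc} the corresponding term is $O(\delta\|f_\lambda\|\|g_\mu\|)$.

In all other cases the integrand in $k^\pm_{\lambda\mu}$, as a function of $y$, has frequencies of size $\max\{\lambda,\mu\}$. Its primitive gains the inverse of this factor. With $\nu=\min\{\lambda,\mu\}$ we obtain
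\[
|k^\pm_{\lambda\mu}(x,x')|\ls\nu\sum_{y\in\{s,-s\}}\la\lambda(y-x)\ra^{-3}\la\mu(\pm y-x')\ra^{-3}.
\]
For either value of $y$, \eqref{osc} implies
\[
|\theta_\lambda(x)-\theta_\mu(x')|\ls\delta\,d_{\lambda\mu}^{-1/4}\la\nu r\ra^\gamma\la\lambda(y-x)\ra\la\mu(\pm y-x')\ra .
\]
By Cauchy-Schwarz the term is bounded by
\[
C\delta\,d_{\lambda\mu}^{1/4}\la\nu r\ra^\gamma\sum_{y\in\{s,-s\}}\|\la\lambda(y-\cdot)\ra^{-1}f_\lambda\|\,\|\la\mu(\pm y-\cdot)\ra^{-1}g_\mu\| .
\]
The mean of $\la\lambda(y-x)\ra^{-2}$ over $s\in[r,r']$ is $O(\la\nu(r'-r)\ra^{-1})$, and the same holds for the second weight. As $\la\nu r\ra\leq\frac r{r'-r}\la\nu(r'-r)\ra$, the mean of the term is $O(\delta d_{\lambda\mu}^{1/4}(\frac r{r'-r})^\gamma\|f_\lambda\|\|g_\mu\|)$. Summation gives \eqref{step3}.

\emph{4. Step: Conclusion.} Split $w_\lambda(t)=f_\lambda+g_\lambda$, where $f_\lambda(x)=w_\lambda(t,x)\mathbf 1_{Z_\Lambda}(\lambda,x-t)$. Since $\|w\|_{X(I)}<\infty$, we have $\|g\|_{\ell^2L^2}\leq\eps(\Lambda)$ for all $t\in I$, with $\eps(\Lambda)\to0$ as $\Lambda\to\infty$. By \eqref{small},
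\[
|\Delta_s(f,f)|\ls\|f^\theta-e^{i\vartheta}f^0\|\leq o(1)\,\delta .
\]
We apply \eqref{step3} to the three remaining parts of $\Delta_s(w,w)$. Together with \eqref{step2} this yields
\begin{align*}
|W(t,r)-W(t,r')|&\leq\frac1{r^2}\int_r^{r'}|n_{\widetilde w}(t,s)-n_w(t,s)|\,ds\\
&\leq\big(C\eps(\Lambda)+o(1)\big)\,\delta\,\frac{(r'-r)^{1-\gamma}}{r^{2-\gamma}} .
\end{align*}
Choosing first $\Lambda$ and then $T$, we get $\delta\leq\delta/2$. Hence $W=0$ on $J$. It follows that $\theta_\lambda=\vartheta$ is a constant $\vartheta_0$ on $J$, and $\widetilde w=e^{i\vartheta_0}w$ on $J$ by \eqref{step2}.

In case (a) we have $\vartheta_0=0$, and a continuity argument finishes the proof. In case (b), part (a) and time reversal give $\widetilde w=e^{i\vartheta_0}w$ on all of $I$. Then $\Theta_{\widetilde w}=\Theta_w$, so $\vartheta_0=0$.
\end{proof}

\section{An interaction Morawetz estimate}\label{sec:mor}
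In this section we prove the a priori estimate for large data. It is stated for $\C^2$-valued functions, so that it also controls the linear flow in the potential of a nonlinear solution. Note that \eqref{GN} holds for such functions, because taking the modulus does not increase the $\dot H^{1/2}$-norm.

\begin{pro}\label{pro:mor}
Let $L>0$, $0<M<M_c$, and let $I$ be compact. Suppose that both components of $v\in C(I,H^{1/2}(\R;\C^2))$ are odd solutions of \eqref{lin}, that $\|v(t)\|^2\leq M$, and that
\begin{equation}\label{nle}
-L\leq n(t,r)\leq\int_{-r}^r|v(t,x)|^2dx .
\end{equation}
Then $\|v\|_{L^2(I,Y)}^2\leq C(L,M)(1+m|I|)$.
\end{pro}

\subsection{Logarithmic coordinates}
For odd $v$ let
\[
\phi(y)=\sqrt2\,v(e^y),\qquad\psi(y)=e^{y/2}\phi(y),\qquad A=-i\partial_y .
\]
Then $\|\psi\|=\|v\|$ and $\|\phi\|=\||x|^{-1/2}v\|$. Since $|D|v$ is the Hilbert transform of the even function $v'$, we have for $\phi\in C_c^\infty(\R)$
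\[
\sqrt2\,e^y(|D|v)(e^y)=\frac1\pi\,\mathrm{p.v.}\!\int\coth(y-y')\phi'(y')\,dy'=\omega(A)\phi(y),
\]
where
\[
\omega(a)=a\coth(\pi a/2)\sim\la a\ra .
\]
This Mellin representation is classical, cf.\ \cite{H}. In particular $\la|D|v,v\ra=\la\omega(A)\phi,\phi\ra$, and for $m=0$ equation \eqref{lin} becomes
\[
i\partial_t\psi=H\psi,\qquad H=e^{-y/2}\omega(A)e^{-y/2}-V(t,e^y).
\]
The function $\omega$ is Lipschitz. For bounded $G$ with $\widehat{G'}\in L^1$, the operator $i[\omega(A),G]$ acts on the Fourier side by the kernel
\begin{equation}\label{fker}
\frac1{\sqrt{2\pi}}\,\frac{\omega(a)-\omega(a')}{a-a'}\,\widehat{G'}(a-a'),
\end{equation}
so its norm on $L^2$ is $O(\|\widehat{G'}\|_{L^1})$.

\begin{lem}\label{lem:emb}
We have $\|v\|_Y\ls\|\phi\|_{H^{-1/20}(\R)}$.
\end{lem}
\begin{proof}
Let $s=\frac{11}{20}$. Then
\[
\sum_\lambda\lambda\|v_\lambda\|_{\lambda,-s}^2\ls\int\sum_\lambda\lambda\la\lambda x\ra^{-2s}|v|^2dx\ls\int\frac{|v|^2}{|x|}\,dx=\|\phi\|^2 .
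\]
Write $\phi=(1+\partial_y)\widetilde\phi$, and let $\widetilde v$ correspond to $\widetilde\phi$. Then $v=\partial_x(x\widetilde v)$, so $\|v_\lambda\|_{\lambda,-s-1}\ls\|\widetilde v\|_{\lambda,-s}$. Hence $\sum_\lambda\lambda\|v_\lambda\|_{\lambda,-s-1}^2\ls\|\phi\|_{H^{-1}}^2$. Interpolation with parameter $\frac1{20}$ gives the claim.
\end{proof}

\subsection{The weight}

\begin{lem}\label{lem:weight}
There is a bounded $F:\R\to\R$ such that $F'\leq0$ is a Schwartz function,
\begin{equation}\label{asym}
|F'(y)|\geq|F'(-y)|\qquad(y\geq0),
\end{equation}
and, for both signs and all $\phi\in H^{1/2}(\R)$,
\begin{equation}\label{weight}
\la\omega(A)\phi,\phi\ra\pm\la i[\omega(A),F]\phi,\phi\ra+\int e^y|F'(y)||\phi|^2dy\geq M_c\int_0^\infty|\phi|^2dy .
\end{equation}
\end{lem}
\begin{proof}
We first verify the known bound $M_c<2.7$, cf.\ \cite{LY}. Let $u$ be the multiple of $(1+|x|^2)^{-2}$ with $M(u)=1$. Its Fourier transform is a multiple of $e^{-|\xi|}$, so $\|(-\Delta)^{1/4}u\|_{L^2}^2=\frac32$. Moreover $\int e^{-ix\cdot\xi}|u|^2dx=e^{-|\xi|}(1+|\xi|+|\xi|^2/3)$, so the left side of \eqref{GN} equals
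\[
\frac1\pi\int_0^\infty e^{-2k}\Big(1+k+\frac{k^2}3\Big)^2dk=\frac7{4\pi}.
\]
Hence $M_c\leq6\pi/7<2.7$.

Let $b=(7/4)^3$, let $R$ be a large constant, and put $\eta(x)=(1+x^2/R^2)^{-1}$. In the variable $|x|=e^y$ we define
\[
F=F_1+F_2,\qquad F_1=\frac b2R^2\eta(x),\qquad F_2=\frac{12}{R+|x|}.
\]
Then
\[
-\partial_yF=\frac{bR^2}4\sech^2(y-\log R)+\frac3R\sech^2\Big(\frac{y-\log R}2\Big),
\]
which implies \eqref{asym} and shows that $e^yF'$ is bounded. It suffices to prove \eqref{weight} for scalar $\phi\in C_c^\infty(\R)$. In terms of $v$ the claim reads
\begin{equation}\label{weightx}
\big\la\big(|D|\pm i[|D|,F]-x\partial_xF\big)v,v\big\ra\geq M_c\int_{|x|\geq1}\frac{|v|^2}{|x|}\,dx .
\end{equation}

Let $h=\eta v$, so that $F_1v=\frac b2R^2h$ and $v=h+R^{-2}x^2h$. We compute
\begin{gather*}
\la i[|D|,F_1]v,v\ra=-b\Imag\la|D|h,x^2h\ra=-b\Imag\int\operatorname{sgn}(\xi)\,\widehat h\,\overline{\partial_\xi\widehat h}\,d\xi,\\
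\la(-x\partial_xF_1)v,v\ra=b\|xh\|^2=b\|\partial_\xi\widehat h\|^2 .
\end{gather*}
With the odd function $f(\xi)=e^{\pm i|\xi|/2}\widehat h(\xi)$ it follows that
\begin{align*}
\mathcal Q:={}&\la|D|h,h\ra+\big\la\big(\pm i[|D|,F_1]-x\partial_xF_1\big)v,v\big\ra\\
={}&\int\Big(b|f'|^2+|\xi||f|^2-\frac b4|f|^2\Big)d\xi .
\end{align*}
The lowest Dirichlet eigenvalue of $-b\partial_\xi^2+\xi$ on $(0,\infty)$ is $a_1b^{1/3}$, where $-a_1=-2.338\ldots$ is the first zero of the Airy function. Therefore
\[
\mathcal Q\geq\Big(2.33\cdot\frac74-\frac{343}{256}\Big)\|h\|^2\geq2.73\,\|h\|^2 ,
\]
and consequently also $\mathcal Q\gs\la|D|h,h\ra+\|\la x\ra h\|^2$.

Next, we have $0\leq\eta\leq1$ and
\[
\int\frac{|\eta(x)-\eta(x')|^2}{|x-x'|^2}\,dx'=\frac{\eta(x)^2}{R^4}\int(x+x')^2\eta(x')^2dx'\ls\frac{\la x\ra^2\eta(x)^2}R .
\]
The double integral formula for the $\dot H^{1/2}$-norm gives
\[
\||D|^{\frac12}h\|\leq\||D|^{\frac12}v\|+CR^{-\frac12}\|\la x\ra h\| ,
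\]
so that $\la|D|v,v\ra\geq\la|D|h,h\ra-CR^{-1/2}\mathcal Q$. Concerning $F_2$, \eqref{fker} shows that
\[
|\la i[|D|,F_2]v,v\ra|\ls R^{-1}\|\phi\|^2\ls R^{-1}\la|D|v,v\ra ,
\]
and $-x\partial_xF_2\geq3|x|^{-1}\mathbf 1_{|x|\geq R}$. Altogether, the left side of \eqref{weightx} is at least
\[
2.73\,(1-CR^{-\frac12})\int\eta^2|v|^2dx+3\int_{|x|\geq R}\frac{|v|^2}{|x|}\,dx .
\]
On $1\leq|x|\leq R$ we have $|x|\eta(x)^2\geq\min\{\eta(1)^2,R/4\}\geq1-2R^{-2}$. For large $R$ we obtain \eqref{weightx}, even with $2.7$ in place of $M_c$.
\end{proof}

\subsection{Core and shells}\label{subsec:core}
In this subsection $v$ is as in Proposition \ref{pro:mor} and $m=0$. Let $K\geq4$ be a large parameter. Constants may depend on $L$, but not on $K$ or $t$. We use the four functions
\[
q_*(a)=\int_0^a\la s\ra^{-1-\gamma}ds,\qquad q_0(a)=\sech a,\qquad q_\pm(a)=\frac{\tanh a}{\sqrt{1+e^{\mp2a}}},
\]
which satisfy $q_0^2+q_+^2+q_-^2=1$. Each of them is real on $\R$, and bounded and holomorphic on $|\Imag a|<\frac34$. For each of them the convolution kernel $k$ of $q'(A)$ obeys
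\begin{equation}\label{kbound}
|k(h)|+|hk'(h)|\ls e^{-|h|/2}.
\end{equation}
For $q_*$ this is a standard property of the Bessel kernel of order $1+\gamma>1$. For the others it follows by shifting the contour, since $|q'(a)|\ls e^{-|a|}$ in the strip.

For $j\in\{0,+,-\}$ let
\[
\psi_j=q_j(A/K)\psi,\qquad\rho_j=|\psi_j|^2,\qquad\phi_j=e^{-y/2}\psi_j=q_j\Big(\frac{A-i/2}K\Big)\phi .
\]
We think of $\psi_0$ as the core and of $\psi_\pm$ as the outgoing and incoming shells. Note that $\sum_j\int\rho_j\leq M$.

The space $\cH\cap H^{1/2}$ corresponds to $\{\psi\in L^2:\phi\in H^{1/2}\}$, in which $C_c^\infty(\R)$ is dense. It is preserved by the operators $q(A/K)$ and by multiplication with bounded Lipschitz functions of $y$. Since $v\in C(I,H^{1/2})$ and $\partial_tv\in L^\infty(I,H^{-1/2})$, this justifies the commutator computations below, and the time derivatives exist almost everywhere.

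The quantity to be controlled is
\[
N:=\int\omega(a)\la a/K\ra^{-1-\gamma}|\widehat\phi(a)|^2da .
\]
Let $\beta(a)=\min\{1,\la a\ra/K\}$ and $\|f\|_K=\|\la A/K\ra^{-1/4}f\|$. The weight in $N$ is comparable to $K\beta(a)\la a/K\ra^{-\gamma}$. Hence
\begin{equation}\label{N1}
\|\phi\|_{H^{-1/20}}^2+\|\phi\|_K^2\ls N,\qquad\|\beta(A)\phi\|_K^2\ls K^{-1}N .
\end{equation}
With $a_K=(a-i/2)/K$ we have
\begin{equation}\label{symb}
|1-q_0(a_K)|\ls\beta(a),\qquad|q_\pm(a_K)|\ls\beta(a)\min\{1,e^{\pm a/K}\},
\end{equation}
and $|q_0(a_K)|^2\leq(1+CK^{-2})\sech^2(a/K)$. Since $\sech^2s\leq\la s\ra^{-2}$, the last bound gives the first of the inequalities
\begin{equation}\label{N2}
N_0:=\la\omega(A)\phi_0,\phi_0\ra\leq(1+CK^{-2})N,\qquad\|\phi_0\|_{L^\infty}^2\ls N\log K .
\end{equation}
The second follows by applying Cauchy-Schwarz to $\|\widehat{\phi_0}\|_{L^1}$.

\begin{lem}\label{lem:q}
For $q\in\{q_*,q_0,q_+,q_-\}$ we have
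\[
iK[H,q(A/K)]=e^{-y/2}\big(\omega(A)p_q(A)-\Pi_q\big)e^{-y/2},
\]
where $p_q(a)=\int_{-1/2}^{1/2}q'(\frac{a+i\tau}K)\,d\tau$, and $\Pi_q$ has the kernel
\[
Kk(K(y-y'))\,\widetilde n(y,y'),\qquad\widetilde n(y,y')=\frac1{y-y'}\int_{y'}^ye^{\frac{y+y'}2-z}n(t,e^z)\,dz .
\]
Moreover, $|\la\Pi_qf,g\ra|\ls\|f\|_K\|g\|_K$.
\end{lem}
\begin{proof}
The formula for the kinetic part follows from $Ae^{-y/2}=e^{-y/2}(A+i/2)$. For a locally Lipschitz function $G$, the commutator $iK[G,q(A/K)]$ has the kernel
\begin{equation}\label{Gker}
-\frac{G(y)-G(y')}{y-y'}\,Kk(K(y-y')).
\end{equation}
Since $\partial_y(V(t,e^y))=-e^{-y}n(t,e^y)$, this gives the formula for $\Pi_q$.

We have $|\widetilde n|+|y-y'||\partial_y\widetilde n|\ls e^{|y-y'|}$. After dilating $y$ by the factor $K$, the operator $\Pi_q$ becomes an operator $\Pi$ with kernel $\varpi(y,y')=k(y-y')\widetilde n(y/K,y'/K)$. By \eqref{kbound},
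\[
|\varpi(y,y')|+|y-y'||\partial_y\varpi(y,y')|\ls e^{-|y-y'|/4}.
\]
By Young's inequality $\Pi$ is bounded on $L^2$, and for $0<|h|\leq1$
\[
\|(\Pi f)(\cdot+h)-\Pi f\|\ls|h|\log(2/|h|)\|f\| .
\]
Thus $\Pi$ maps $L^2$ to $H^{1/2}$. Being symmetric, it maps $H^{-1/2}$ to $L^2$, and by interpolation $H^{-1/4}$ to $H^{1/4}$. Undoing the dilation gives the estimate.
\end{proof}

The following truncated virial inequality contains one unfavorable term, namely the attraction of the core by the shells. Let
\[
G_0(y)=\int_y^\infty|\phi_0(z)|^2dz,\qquad\rho_1=\rho_++\rho_- .
\]

\begin{lem}\label{lem:vir}
We have
\[
\frac d{dt}\la Kq_*(A/K)\psi,\psi\ra\geq N-\frac{N_0}{M_c}\int\rho_0-\int G_0\rho_1-CK^{-\frac12}N .
\]
\end{lem}
\begin{proof}
We apply Lemma \ref{lem:q} with $q=q_*$. Since $p_{q_*}(a)=(1+O(K^{-1}))\la a/K\ra^{-1-\gamma}$, the kinetic part equals $(1+O(K^{-1}))N$. By \eqref{N1} and \eqref{symb},
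\[
\la\Pi_{q_*}\phi,\phi\ra=\la\Pi_{q_*}\phi_0,\phi_0\ra+O(K^{-\frac12}N).
\]
In the variables $h=y-y'$ and $z=y'+\tau h$, the form $\la\Pi_{q_*}\phi_0,\phi_0\ra$ equals
\[
\int_0^1\!\!\iint Kk(Kh)\,e^{(\frac12-\tau)h}\,n(t,e^z)\,\phi_0(z-\tau h)\cdot\overline{\phi_0(z+(1-\tau)h)}\,dz\,dh\,d\tau .
\]
We have $\int k=q_*'(0)=1$, $\|\phi_0\|^2\ls N$ and $\|\phi_0(\cdot+h)-\phi_0\|^2\ls|h|N$. Hence this expression is $\int n(t,e^z)|\phi_0(z)|^2dz+O(K^{-1/2}N)$.

By \eqref{nle} and $\sum_jq_j^2=1$,
\[
\int n(t,e^z)|\phi_0|^2dz\leq\la G_0\psi,\psi\ra=\int G_0(\rho_0+\rho_1)+\sum_{j\in\{0,+,-\}}\la[q_j(A/K),G_0]\psi,\psi_j\ra .
\]
By \eqref{Gker} and \eqref{N2}, the last sum is $O(K^{-1}N\log K)$. Finally, Newton's theorem and \eqref{GN}, applied to the radial function which corresponds to $\psi_0$, give
\[
\int G_0\rho_0=\frac12\iint\frac{\rho_0(y)\rho_0(y')}{\max\{e^y,e^{y'}\}}\,dy\,dy'\leq\frac{N_0}{M_c}\int\rho_0 .\qedhere
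\]
\end{proof}

Next we show that each of the three densities approximately satisfies its own continuity equation, and that the shells move with unit speed.

\begin{lem}\label{lem:cont}
Let $G=G(y)$ be real with $\|G\|_{L^\infty}+\|\la a\ra\widehat{G'}\|_{L^1}\ls1$. Then
\begin{align}
\frac d{dt}\int G\rho_0&=\la i[\omega(A),G]\phi_0,\phi_0\ra+O(K^{-\frac12}N),\label{cont0}\\
\frac d{dt}\int G\rho_\pm&=\pm\int G'e^{-y}\rho_\pm+O(K^{-\frac12}N).\label{contpm}
\end{align}
\end{lem}
\begin{proof}
For $j\in\{0,+,-\}$, Lemma \ref{lem:q} gives
\[
\frac d{dt}\int G\rho_j=\la i[\omega(A),G]\phi_j,\phi_j\ra+\frac2K\Real\big\la(\omega(A)p_{q_j}(A)-\Pi_{q_j})\phi,G\phi_j\big\ra .
\]
Since $q_j'$ decays exponentially, $K^{-1}|\omega p_{q_j}|(a)\ls\beta(a)\la a/K\ra^{-1/2}$. Since $G$ is bounded and Lipschitz, $\|G\phi_j\|_K\ls\|\phi\|_K$. By \eqref{N1} the last term is bounded by
\[
C\big(\|\beta(A)\phi\|_K+K^{-1}\|\phi\|_K\big)\|\phi\|_K\ls K^{-\frac12}N .
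\]
This proves \eqref{cont0}.

For \eqref{contpm} we treat the sign $+$, the other being symmetric. As $i[A,G]=G'$, it remains to bound $\la i[\omega(A)-A,G]\phi_+,\phi_+\ra$. The derivative of $\omega(a)-a=2a/(e^{\pi a}-1)$ is $O(\min\{1,e^{-a}\})$. By \eqref{symb}, the difference quotient of this function at $a,a'$, multiplied by $|q_+(a_K)q_+(a'_K)|$, is bounded by
\[
C\beta(a)\beta(a')e^{-|\min\{a,a'\}|/K}\ls\frac{\beta(a)}{\la a/K\ra^{1/4}}\,\frac{\beta(a')}{\la a'/K\ra^{1/4}}\,\la a-a'\ra .
\]
By \eqref{fker} and Young's inequality the term is $O(\|\beta(A)\phi\|_K^2)=O(K^{-1}N)$.
\end{proof}

\subsection{Proof of Proposition \ref{pro:mor}}
With $F$ from Lemma \ref{lem:weight} and $J=\rho_+-\rho_-$, define
\[
\mathcal I=\iint F(y-y')(\rho_0+\rho_1)(y)\,J(y')\,dy\,dy',\qquad\mathcal M=\la Kq_*(A/K)\psi,\psi\ra+\frac{\mathcal I}{M_c}.
\]
Then $|\mathcal M|\ls K$. Suppose first that $m=0$. The convolution of $F$, or of its reflection, with any of the densities is admissible in Lemma \ref{lem:cont}. The product rule therefore gives
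\[
\frac d{dt}\mathcal I=\mathcal I_0+\mathcal I_1+O(K^{-\frac12}N),
\]
where, with $F_{y'}=F(\cdot-y')$,
\begin{align*}
\mathcal I_0&=\sum_\pm\int\rho_\pm(y')\Big(\pm\la i[\omega(A),F_{y'}]\phi_0,\phi_0\ra+\int e^{y-y'}|F'(y-y')||\phi_0(y)|^2dy\Big)dy',\\
\mathcal I_1&=\iint|F'(y-y')|\Big(e^{-y'}\rho_1(y)\rho_1(y')-e^{-y}J(y)J(y')\Big)dy\,dy' .
\end{align*}
We apply \eqref{weight} to the translates of $\phi_0$ and obtain
\[
\mathcal I_0\geq M_c\int G_0\rho_1-N_0\int\rho_1 .
\]
In $\mathcal I_1$ we use $|J|\leq\rho_1$ and symmetrize. By \eqref{asym},
\[
\mathcal I_1\geq\iint_{y>y'}\big(|F'(y-y')|-|F'(y'-y)|\big)\big(e^{-y'}-e^{-y}\big)\rho_1(y)\rho_1(y')\,dy\,dy'\geq0 .
\]
When we add the inequality of Lemma \ref{lem:vir}, the terms $\int G_0\rho_1$ cancel. By \eqref{N2},
\[
\frac d{dt}\mathcal M\geq N-\frac{N_0}{M_c}\int(\rho_0+\rho_1)-CK^{-\frac12}N\geq\Big(1-\frac M{M_c}-CK^{-\frac12}\Big)N .
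\]
We fix $K=K(L,M)$ so that the last bracket is at least $\frac12(1-M/M_c)$.

If $m>0$, then $\partial_tv$ contains the additional term $-iBv$. The functional $\mathcal M$ is the sum of a bounded quadratic and a bounded quartic form on $L^2$, so this term changes $\frac d{dt}\mathcal M$ by $O(Km)$. In all cases, integration over $I$ gives
\[
\int_IN\,dt\leq C(L,M)(1+m|I|).
\]
The claim follows from \eqref{N1} and Lemma \ref{lem:emb}.\qed

\section{Proofs of the main results}\label{sec:proofs}
We work with $w$ in place of $u$, denote the initial datum by $w_0$, and regard $\cB$ as a subset of $\cH$. By time reversal it is enough to treat $t\geq0$.

\subsection{Proof of Theorem \ref{thm:local}}
Uniqueness is Proposition \ref{pro:uniq}(a). Conservation of mass and persistence of $H^{1/2}$-regularity follow from Proposition \ref{pro:lin}.

Let $\eps=\eps_0/4$ and $M=\|w_0\|^2$, and suppose that $\int_{|x|\leq2R}|w_0|^2\leq\eps$. Let $T=cR/(1+M)$. If $c$ is small enough, \eqref{locmass} shows that every nonlinear solution $\widetilde w$ whose datum is sufficiently close to $w_0$ satisfies
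\begin{equation}\label{tame}
n_{\widetilde w}\in\cN([0,T'],M+1,R)
\end{equation}
for all $T'\leq T$ in its interval of existence. If the datum belongs to $H^{1/2}$, then \cite[Theorem 1]{L} provides a local solution, which is radial by uniqueness in $H^{1/2}$. By \eqref{tame} and \eqref{env} its $H^{1/2}$-norm stays bounded up to time $T$. Hence it exists on $[0,T]$.

Now approximate $w_0$ by data in $\cH\cap H^{1/2}$. By Proposition \ref{pro:lin} a subsequence of the solutions $w_k$ converges in $C([0,T],\cH)$ to some $w$. Then $n_{w_k}\to n_w$ uniformly, so $w$ is a nonlinear solution with datum $w_0$.

The same compactness argument applies to any sequence of data converging to $w_0$ in $\cH$. By uniqueness, the whole sequence of solutions converges to $w$ on $[0,T]$. Finally, if $w$ exists on a compact interval $I$, then one radius $R$ works for all $w(t)$ with $t\in I$. Continuous dependence on $I$ follows in finitely many steps.\qed

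\subsection{Proof of Theorem \ref{thm:global}}
Let $w$ be the maximal solution on $[0,T_*)$ with datum $w_0\in\cB$ of mass $M$. We claim that every solution $v$ of \eqref{lin} with potential $V_w$ satisfies
\begin{equation}\label{kato}
\|v\|_{L^2([0,T],Y)}^2\leq C(M)(1+mT)\|v(0)\|^2\qquad(T<T_*).
\end{equation}
Suppose first that $w_0,v(0)\in H^{1/2}$. If $\sigma=1$, we normalize $\|v(0)\|^2=(M_c-M)/2$ and apply Proposition \ref{pro:mor} to the pair $(w,v)$. If $\sigma=-1$, then $-M\leq n_w\leq0$. We normalize $\|v(0)\|^2=M_c/2$ and apply the proposition to $(0,v)$. In general, we truncate $w_0$ and $v(0)$ in frequency. The resulting nonlinear and linear solutions converge in $C([0,T],\cH)$ by Theorem \ref{thm:local} and Proposition \ref{pro:lin}, and \eqref{kato} follows from Fatou's lemma.

Let $I=[0,T_*)$, and assume that $T_*<\infty$ or $m=0$. Then \eqref{kato} with $v=w$ and \eqref{XYsum} show that $\|w\|_{X(I)}<\infty$. For each $\lambda$, the functions
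\[
P_\lambda S(-t)w(t)=w_\lambda(t,\cdot+t),\qquad t\in I,
\]
have Fourier support in a fixed bounded set and are dominated by $w_\lambda^*\in L^2$. Hence they form a precompact subset of $L^2$. Since $\sum_\lambda\|w_\lambda^*\|^2<\infty$, we conclude that
\begin{equation}\label{compact}
\{S(-t)w(t):t\in I\}\text{ is precompact in }\cH .
\end{equation}
If $T_*$ were finite, then $w(I)$ would be precompact too. Theorem \ref{thm:local} would give a uniform time of existence for the data $w(t)$, which contradicts maximality. Thus $T_*=\infty$. The other assertions are contained in Theorem \ref{thm:local}.\qed

\subsection{Proof of Theorem \ref{thm:scat}}
For a global nonlinear solution $w$ let
\[
w^\sharp(t)=e^{-i\Theta_w(t)}S(-t)w(t).
\]

\emph{1. Step: Scattering.} Let $h\in\cH$ with $\widehat h\in C_c^\infty(\R\setminus\{0\})$. Such functions are dense, and $S(t)h(x)=g(x-t)-g(-x-t)$ for a Schwartz function $g$. If $w$ has mass at most $M$, then
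\[
\big\|\big(V_w(t,\cdot)-V_w(t,1+t)\big)S(t)h\big\|\leq M\Big\|\Big(\frac1{|x|}-\frac1{1+t}\Big)S(t)h\Big\|\leq\frac{C(h)M}{(1+t)^2}.
\]
Differentiating $\la w^\sharp(t),h\ra$, we obtain
\begin{equation}\label{weak}
|\la w^\sharp(t)-w^\sharp(t'),h\ra|\leq C(h,M)\,T^{-1}\qquad(t,t'\geq T).
\end{equation}
Thus $w^\sharp(t)$ converges weakly. By \eqref{compact} it converges strongly, and we denote the limit by $w^\sharp(\infty)=\Omega(w_0)$. Clearly $\|\Omega(w_0)\|=\|w_0\|$. The mass of a free wave concentrates in the region $|x|=t+o(t)$, so
\[
(1+t)\Theta_w'(t)=\sigma\int\min\Big\{1,\frac{1+t}{|x|}\Big\}|w(t,x)|^2dx\to\sigma\|w_0\|^2 .
\]
This gives the asymptotics of the phase.

\emph{2. Step: $\Omega$ is continuous and injective.} For fixed $t$ the map $w_0\mapsto w^\sharp(t)$ is continuous. By \eqref{weak}, $\Omega$ is continuous from the norm topology to the weak topology. As it preserves the norm, it is continuous. Injectivity follows from Proposition \ref{pro:uniq}(b), whose hypothesis \eqref{hyp} was verified in the proof of Theorem \ref{thm:global}.

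\emph{3. Step: A compactness property.} Let $w_+\in\cB$, and let $w_k$ be solutions with data in $\cB$. Suppose that $w_k^\sharp(t_k)\to w_+$ for some $t_k\in(0,\infty]$ with $t_k\to\infty$. We claim that a subsequence of $w_k(0)$ converges to some $w_0\in\cB$ with $\Omega(w_0)=w_+$.

We have $\|w_k^\sharp(t)\|=\|w_k^\sharp(t_k)\|\to\|w_+\|$. Using \eqref{weak} with $h$ close to $w_+$, we see that
\[
e(T):=\limsup_{k\to\infty}\,\sup_{t\geq T}\|w_k^\sharp(t)-w_+\|\to0\qquad(T\to\infty).
\]
Moreover $\int_{|x|\leq1}|S(t)w_+|^2\to0$. Hence there are $t_0$, $k_0$ and $L$ such that $n_{w_k}\in\cN([t_0,T],L,1)$ for all $k\geq k_0$ and all $T>t_0$.

Fix such a $T$, and let $v_k$ solve \eqref{lin} with potential $V_{w_k}$ and
\[
v_k(T)=e^{i\Theta_{w_k}(T)}S(T)w_+ .
\]
These data lie in a compact set. By Proposition \ref{pro:lin}, the sequence $v_k(t_0)$ is precompact and $\limsup_k\|w_k(t_0)-v_k(t_0)\|\leq e(T)$. As $T$ is arbitrary, the sequence $w_k(t_0)$ is totally bounded. A subsequence converges, and its limit belongs to $\cB$ because it has norm $\|w_+\|$. By Theorem \ref{thm:global}, the corresponding solutions converge locally uniformly in time to a global solution $w$. It satisfies $\|w^\sharp(T)-w_+\|\leq e(T)$ for all $T$, which proves the claim.

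\emph{4. Step: Conclusion.} Given $w_+\in\cB$, take the solution which equals $S(k)w_+$ at time $k$. Multiplication by a constant of modulus one does not change $\Theta$, so we obtain solutions $w_k$ with $w_k^\sharp(k)=w_+$. The third step with $t_k=k$ shows that $\Omega$ is surjective. With $t_k=\infty$, together with injectivity, it shows that $\Omega^{-1}$ is continuous.\qed

\subsection{Proof of Theorem \ref{thm:unif}}
Let $w_0\neq0$ be as small as we please, and let $0<\eps<1$. Let $w$ and $\widetilde w$ be the solutions with data $w_0$ and $(1-\eps)w_0$, and let $w_+$ and $\widetilde w_+$ be their scattering data. By Theorem \ref{thm:scat},
\[
\|w(t)-\widetilde w(t)\|=\big\|w_+-e^{i(\Theta_{\widetilde w}(t)-\Theta_w(t))}\widetilde w_+\big\|+o(1)\qquad(t\to\infty).
\]
The two masses differ, so the continuous function $\Theta_{\widetilde w}-\Theta_w$ is unbounded. Therefore
\[
\limsup_{t\to\infty}\|w(t)-\widetilde w(t)\|^2\geq\|w_+\|^2+\|\widetilde w_+\|^2>\|w_0\|^2 .
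\]
Choose $t_1>0$ with $\|w(t_1)-\widetilde w(t_1)\|\geq\|w_0\|$, and apply \eqref{scale} to both solutions with the factor $t_1/T$. The new data have norm at most $\|w_0\|$ and distance $\eps\|w_0\|$, while the distance of the new solutions at time $T$ is at least $\|w_0\|$. Since $\eps$ is arbitrary, the theorem follows.\qed

\end{document}
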